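# Low-Rate BCH Codes Achieve Capacity via Global Correlation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Binary linear codes with a doubly transitive symmetry group achieve capacity on the erasure channel. Whether they do so on the binary symmetric channel has been open, even for BCH codes. We answer this question for all rates below an absolute constant $R_0>0$.

More precisely, doubly transitive codes of limiting rate $R<R_0$ have vanishing bit error probability on *every* binary memoryless symmetric channel of capacity greater than $R$. No nesting property is assumed.

The proof conditions the posterior distribution on a few random code bits, as in the global correlation rounding of Barak, Raghavendra and Steurer. This yields identities for the optimal estimator of a bit. If the estimator is neither useless nor perfect, they contradict a counting bound for symmetric tensors.

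## 1 Introduction

This paper studies whether symmetry alone makes a code optimal against random noise. A code is *doubly transitive* if the coordinate permutations preserving it can map any ordered pair of distinct coordinates to any other. Examples include Reed–Muller codes and extended BCH codes. Kudekar, Kumar, Mondelli, Pfister, Şaşoğlu and Urbanke [KKM+17] proved that all doubly transitive linear codes achieve capacity on the erasure channel. There, failure to decode a bit is a monotone event, so sharp threshold theorems apply.

Bit flips give no such monotone event. Reed–Muller codes are now known to achieve capacity on all binary memoryless symmetric (BMS) channels [RP24, AS23]. These proofs find, inside the code, shorter codes of almost the same rate, and they do not cover BCH codes. The question remains whether double transitivity suffices.

### 1.1 Our results

Let $X$ be a uniformly random codeword and $Y$ the channel output. The *bit error probability* is the error probability of the best guess for $X_i$ given $Y$, averaged over $i$. Block lengths tend to infinity throughout.

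**Theorem 1.1.** *There is an absolute constant $R_0>0$ with the following property. Let $(C_n)$ be doubly transitive binary linear codes whose rates tend to $R<R_0$. On every BMS channel of capacity greater than $R$, the bit error probability of $C_n$ tends to $0$.*

**Mutual information.** On sufficiently noisy binary symmetric channels (BSCs), we also determine what happens above capacity.

**Theorem 1.2.** *Fix a BSC of capacity $\kappa<R_0$. Doubly transitive binary linear codes of length $n$ and any limiting rate $R$ satisfy $I(X;Y)/n\to\min\{R,\kappa\}$.*

**BCH codes.** Extended primitive narrow-sense BCH codes are doubly transitive and attain every limiting rate [KKM+17].

**Corollary 1.3.** *Theorem 1.1 holds for primitive narrow-sense binary BCH codes, extended or not.*

**Limitations.** We do not settle the question at all rates. The constant $R_0$ given by our proof is small, and we have not computed it. We obtain no rate of convergence and no bound on the block error probability.

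### 1.2 Related works

**Symmetric codes beyond erasures.** Hązła, Samorodnitsky and Sberlo [HSS21] convert erasure decoding into bounds on the weight distribution. On a BSC with flip probability $p$, this approach reaches the rate $1-\log_2(1+2\sqrt{p(1-p)})$, which is about half the capacity in our regime. Rao and Sprumont [RS22] also study symmetric codes on the BSC. Pfister and Reeves [PR25] reach capacity for doubly transitive codes that have a nesting property. Like Reeves and Pfister [RP24], we show that the variance of the estimator of a bit vanishes for almost every noise level.

**Conditioning.** Barak, Raghavendra and Steurer [BRS11] showed that conditioning on random *seed* variables removes global correlation, because each seed lowers a bounded potential. Related arguments appear in [Mon08, RT12]. Lemma 5.1 applies this idea to the posterior of a code.

**Gaussian limits of polynomials.** De and Servedio [DS14] and Herry, Malicet and Poly [HMP24] express low-degree polynomials in terms of asymptotically independent Gaussian ones. Lemma 3.1 is a version of their decomposition. We prove the form we need in Appendix A.

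## 2 Our techniques

This section is informal. Let $f$ be the conditional mean of one code bit given the other outputs, multiplied by the true bit. Its mean $q$ satisfies $\operatorname{Var}f=q(1-q)$, and $q>0$ below capacity. So it suffices to show that $f$ is nearly constant.

**Seeds give orthogonality.** At a typical noise level, revealing a small fraction of the code bits hardly changes $f$. Hence $f$ is close to a low-degree polynomial of the noise, and converges to a function $F$ of independent Gaussians. These Gaussians are themselves polynomials of the noise. A decoder who knows the seeds can replace the noise on them, and thereby compute derivatives of $F$. Since the seeds hardly help, these derivatives are orthogonal to the error $1-F$. We deduce that the average Hermite degree of $F$ is at least $2+c$ for an absolute constant $c>0$.

**Symmetric tensors give trees.** Up to a known nonlinearity, the estimators of the $n$ bits are the partial derivatives of one function, the log-likelihood of the output. Low global correlation forces its Fourier tensors to split into tree-like pieces. The Hermite degree of a derivative corresponds to the degree of a vertex, and a tree has average degree less than $2$.

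**The role of the rate.** The nonlinearity is $f\mapsto\operatorname{atanh}(\theta f)$, where $\theta=1-2p$. For small $\theta$ it is nearly linear, so the two bounds conflict. Only this comparison needs a noisy channel.

## Organization

Section 3 fixes notation and Section 4 gives an example. Section 5 analyzes conditioning on seeds. Sections 6 and 7 prove the upper and lower bounds on the average degree, and Section 8 combines them.

## 3 Preliminaries

### 3.1 Codes and Estimators

We view a code as a subgroup $C\subseteq\{\pm1\}^n$, and assume it is doubly transitive. The BSC of *bias* $\theta\in(0,1)$ outputs $Y_j=X_jZ_j$, where the $Z_j$ are independent signs of mean $\theta$. For $S\subseteq[n]$, let
$$f_i^S=X_i\,\mathbb E[X_i\mid Y_{\sim i},X_{S\setminus i}],\qquad f_i=f_i^\emptyset,\qquad u_i=\operatorname{atanh}(\theta f_i),$$
where $Y_{\sim i}$ omits coordinate $i$. By linearity of the code, $f_i^S$ is a function of the noise outside $S\cup\{i\}$. We write $q_n(\theta)=\mathbb Ef_i^2$.

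Call a function $H$ of $z_{\sim i}$ *odd given $S$* if $H(cz)=c_iH(z)$ for every $c\in C$ that equals $1$ on $S\setminus i$. Then $X_iH(Z)$ is determined by $(Y_{\sim i},X_{S\setminus i})$, so
$$\mathbb E[(1-f_i^S)H]=0.\tag{3.1}$$
For example, $f_i$ and $f_i^3$ are odd given $\emptyset$.

### 3.2 Polynomials and Tensors

Let $\sigma=\sqrt{1-\theta^2}$ and $\chi_j=(Z_j-\theta)/\sigma$. We expand functions in the orthonormal basis $\chi_J=\prod_{j\in J}\chi_j$. We write $P^{=k}$ for the degree-$k$ part, $\partial_J$ for the formal derivative in the variables $\chi_j$ with $j\in J$, and $\mathrm T_\rho P=\sum_k\rho^kP^{=k}$. For homogeneous $B$, let $\partial_B=\sum_J\hat B(J)\partial_J$. We use hypercontractivity: $\|P\|_4\le C_{\theta,d}\|P\|_2$ if $P$ has degree at most $d$ [O'D14].

The function $L(z)=\ln\sum_{c\in C}\prod_j(1+\theta c_jz_j)$ equals $\ln(1+\theta z_if_i)$ plus a function of $z_{\sim i}$. Therefore
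$$\partial_iL=\sigma u_i.\tag{3.2}$$

We identify a homogeneous polynomial of degree $d$ with the symmetric tensor that has entries $\hat P(J)/\sqrt{d!}$ and vanishes on the *diagonals*, where two indices coincide. The index positions of a tensor $T$ are its *legs*. A set $E$ of legs defines a *flattening* $T_E$, a matrix with rows indexed by $[n]^E$. Let $\rho_E(T)=T_ET_E^\top$. For $D\subseteq E$, the matrix $\rho_D(T)$ is a partial trace of $\rho_E(T)$.

### 3.3 Limits

Limits in $n$ are taken along a fixed nonprincipal ultrafilter. Bounded sequences of vectors, modulo those whose norm tends to $0$, form a Hilbert space. A bounded sequence of tensors is *connected* if $\|T_E\|_{\rm op}\to0$ for every nonempty proper set $E$ of legs.

Let $\mathcal H_d$ be the Hilbert space of sequences of homogeneous degree-$d$ polynomials with *low influences*, meaning $\max_j\|\partial_jP\|\to0$. Let $h_\alpha$ denote the orthonormal Hermite polynomials.

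**Lemma 3.1 (Gaussian coordinates).** *There are connected unit vectors $\xi_l\in\mathcal H_{d_l}$, with $d_l\ge1$, such that:*

1. *Any finitely many of the $\xi_l$ converge in law and in moments to independent standard Gaussians $\zeta_l$.*
2. *The $h_\alpha(\xi)$ with $\sum_l\alpha_ld_l=d$ form an orthonormal basis of $\mathcal H_d$. In particular, $h_\alpha(\xi)$ is the top-degree part of $\xi^\alpha/\sqrt{\alpha!}$.*
3. *For every polynomial $p$, we have $\partial_{\xi_l}\,p(\xi)=(\partial_lp)(\xi)$.*

Call an $L^2$-bounded sequence $g$ *stable* if $g^{=k}\in\mathcal H_k$ for all $k$ and $\lim_k\lim_n\|g^{>k}\|=0$. Expanding it in the above basis defines its *Gaussian limit* $G=\sum G_\alpha h_\alpha(\zeta)$. By polynomial approximation, finitely many stable sequences converge jointly in law to their Gaussian limits. We write
$$\mathcal E(G)=\mathbb E|\nabla G|^2=\sum_\alpha|\alpha|G_\alpha^2.$$

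## 4 Warmup – A Cubic Example

This example is only an illustration. Let $M$ be an orthogonal matrix with entries $\pm n^{-1/2}$, let $\xi=M\chi$, and consider $P=\sum_j\chi_j(\xi_j^2-1)$. Then
$$\partial_iP\approx(\xi_i^2-1)+2\xi_i',\qquad \xi_i'=\sum_jM_{ji}\chi_j\xi_j .$$
Both terms are quadratic in the noise. However, $\xi_i'$ is connected, so it is a single Gaussian coordinate. The two terms have variances $2$ and $4$ and Hermite degrees $2$ and $1$, so the average degree is $4/3$.

This is the average degree of a path on three vertices. Indeed, the coefficient $M_{ji}M_{jk}$ of $\chi_i\chi_j\chi_k$ has the shape of a path. Fixing the middle index splits it into two factors, and fixing an end index leaves one. Section 6 shows that connected invariant tensors behave like this in general.

## 5 Conditioning on Seeds

**Conditional Variance and Global Correlation.** Let $S$ contain each coordinate independently with probability $\eta$, and let $\Sigma=\operatorname{Cov}(X\mid Y,S,X_S)$. Our first lemma finds seeds that remove global correlation while barely changing the estimator.

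**Lemma 5.1.** *After passing to a subsequence, $q(\theta)=\lim q_n(\theta)$ exists for every $\theta$, and almost every $\theta$ is* good *in the following sense. There are a constant $K$ and countably many sequences of seed densities, whose limits $\eta\in(0,\frac12]$ accumulate at $0$, such that*
$$\lim_n\mathbb E(f_i^S-f_i)^2\le K\eta\qquad\text{and}\qquad\mathbb E\|\Sigma\|_F^2=O_\eta(n).$$

*Proof.* Let $\Delta_n(\theta,\eta)=\mathbb E(f_i^S-f_i)^2=\mathbb E(f_i^S)^2-\mathbb Ef_i^2$, and let $g(t)=t\operatorname{atanh}(\theta t)$. Differentiating in the bias of one coordinate at a time gives, in nats,
$$\frac d{d\theta}H(X\mid Y,S,X_S)=-n(1-\eta)\big(g(1)-\mathbb Eg(f_i^S)\big).$$
Since $g(t)-\theta t^2$ is even and convex, Jensen's inequality yields
$$\frac d{d\theta}H(X_S\mid Y,S)\le-n\big(\mathbb Eg(f_i^S)-\mathbb Eg(f_i)\big)\le-n\theta\Delta_n .$$
This entropy lies in $[0,\eta n]$, so $\int_0^1\theta\Delta_n\,d\theta\le\eta$.

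The quantity $\mathbb E(f_i^S)^2$ is nondecreasing in $\theta$ and $\eta$. By Helly's selection theorem, we may assume that it converges for all $\theta$ and all $\eta\in\{0,\frac12,\frac14,\dots\}$. Fatou's lemma then gives $\liminf_{\eta\to0}\lim_n\Delta_n/\eta<\infty$ for almost every $\theta$.

Adding a seed $j$ lowers the expected variance of $X_i$ by at least $\Sigma_{ij}^2$, as in [BRS11]. Hence $\frac d{d\eta}\mathbb E\operatorname{Tr}\Sigma\le-\mathbb E\|\Sigma\|_F^2$. Some density in $[\eta/2,\eta]$ therefore has $\mathbb E\|\Sigma\|_F^2\le2n/\eta$. Switching to it at most doubles $K$. ∎

For the rest of this section, $\theta$ is good and the ultrafilter contains the chosen subsequence. Fix any sequence of coordinates $i=i_n$, and drop this subscript.

Let $\mathrm A_S$ average over $Z_S$. Since $f^S$ does not depend on $Z_S$,
$$\sum_k\big(1-(1-\eta)^k\big)\|f^{=k}\|^2=\mathbb E(f-\mathrm A_Sf)^2\le\mathbb E(f-f^S)^2 .$$
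The same holds for $u$, up to a constant factor. By double transitivity, $\|\partial_jf^{=k}\|^2\le k/(n-1)$, and similarly for $u$. Thus $f$ and $u$ are stable, and
$$\sum_kk\,W_k\le K,\qquad\text{where } W_k=\lim_n\|f^{=k}\|^2.\tag{5.1}$$
Their Gaussian limits satisfy $|F|\le1$, $\mathcal E(F)\le K$ and $U=\operatorname{atanh}(\theta F)$.

**Derivatives Are Orthogonal to the Error.** Let $y=1-F$. The pairing $\langle y,\partial_l\partial_my\rangle$ is defined by its Hermite series, which converges absolutely because $\mathcal E(F)<\infty$. Integration by parts gives
$$\langle y,\partial_l\partial_my\rangle+\mathbb E[\partial_ly\,\partial_my]=\mathbb E[\zeta_l\,y\,\partial_my]=\tfrac12\mathbb E[(\zeta_l\zeta_m-\delta_{lm})y^2].\tag{5.2}$$

**Lemma 5.2.** *For all $l,m$,*
$$\mathbb E[yF]=\mathbb E[yF^3]=0,\qquad\langle y,\partial_ly\rangle=\langle y,\partial_l\partial_my\rangle=0.\tag{5.3}$$

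*Proof.* The first two identities follow from (3.1).

Let $B$ be $\xi_l$ or the top-degree part of $\xi_l\xi_m$, and let $d$ be its degree. In the second case, $\partial_B=\partial_{\xi_l}\partial_{\xi_m}$. Define
$$H_S=\sum_J\omega_J\hat B(J)\,\mathrm A_S\partial_Jf,\qquad\omega_J=\eta^{-d}\,\mathbf 1[J\subseteq S].$$
This is a linear combination of restrictions of $f$ in which $z_S$ is fixed, so it is odd given $S$.

The $\omega_J$ have mean $1$. Their covariances are at most $\eta^{-d}$, and vanish for disjoint sets. Applying Cauchy–Schwarz to each Fourier coefficient gives
$$\mathbb E(H_S-\mathrm A_S\partial_Bf)^2\le\eta^{-d}\sum_j\|\partial_jB\|^2\sum_{V\ni j}|V|^d(1-\eta)^{|V|-d}\hat f(V)^2=O_\eta(1/n).$$
The last step holds because the inner sum is the same for all $j\ne i$, and is zero for $j=i$.

By Lemma 3.1, $\lim\|(\partial_Bf)^{=k}\|^2\le(k+d)^2W_{k+d}$. Hence
$$\lim_n\mathbb EH_S^2\le\sum_k(1-\eta)^k(k+d)^2W_{k+d}=o(1/\eta)\quad\text{as }\eta\to0,$$
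by (5.1) and dominated convergence. For $B=\xi_l$ the factor $(k+d)^2$ improves to $k+d$, and the bound improves to $K$.

The average of $H_S$ over $S$ is $\mathrm T_{1-\eta}\partial_Bf$. So (3.1) gives
$$\lim_n\big|\langle1-f,\mathrm T_{1-\eta}\partial_Bf\rangle\big|=\lim_n\big|\mathbb E[(f^S-f)H_S]\big|\le\sqrt{K\eta\cdot o(1/\eta)}.$$
Letting $\eta\to0$ proves the claim. ∎

**No Common Factors.** Next we use low global correlation to show that no Gaussian coordinate affects a positive fraction of the estimators.

**Lemma 5.3.** *For every $k\ge1$, the tensor of $L^{=k+1}/\sqrt n$ is connected.*

*Proof.* We first claim that $\frac1n\sum_i\|\partial_\xi u_i^{=k}\|^2\to0$ for each $\xi=\xi_l$. Suppose not. Then the summand is bounded away from $0$ for a positive fraction of the $i$.

All covariances below are conditional on $(Y,S,X_S)$. We have
$$\mathbb E\sum_i\operatorname{Cov}(\xi,X_i)^2\le\mathbb E\big[\|\Sigma\|_F\operatorname{Cov}(\xi,\xi)\big]\le(\mathbb E\|\Sigma\|_F^2)^{1/2}\|\xi\|_4^2=O_\eta(\sqrt n).$$
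Apply Markov's inequality to a weighted sum over the countably many seed densities. This gives $i=i_n$ in the above fraction with $\mathbb E\operatorname{Cov}(\xi,X_i)^2\to0$ for all of them.

Take $H_S$ as above, with $B=\xi$. Neither $H_S$ nor $f^S$ depends on whether $i\in S$, so we may condition on $i\notin S$. By Bayes' rule,
$$(1-\theta Z_i)(1-f^S)H_S=\big(X_i-\mathbb E[X_i\mid Y,S,X_S]\big)\cdot X_i(1+\theta Z_if^S)H_S.$$
The second factor on the right is determined by $(Y,S,X_S)$ and is bounded in $L^2$. Therefore $\mathbb E[\xi(1-\theta Z_i)(1-f^S)H_S]\to0$. Averaging over $Z_i$ and using $\|\partial_i\xi\|\to0$ gives $\mathbb E[\xi(1-f^S)H_S]\to0$. By Hölder's inequality,
$$\lim_n\big|\mathbb E[\xi(1-f)H_S]\big|\le\lim_n\|\xi\|_4\|f^S-f\|_4\|H_S\|_2=O(\eta^{1/4}).$$
Letting $\eta\to0$, we obtain $\mathbb E[\zeta_l\,y\,\partial_ly]=0$. Now (5.2) and (5.3) give $\partial_lF=0$. Hence $\partial_lU=0$ and $\|\partial_\xi u_i^{=k}\|\to0$, a contradiction. This proves the claim.

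The operator $\partial_{h_\alpha(\xi)}$ is a multiple of a product of operators $\partial_{\xi_l}$. So the claim extends from $\xi$ to every $Q\in\mathcal H_d$ with $d\ge1$.

By (3.2), the tensor in the lemma is bounded and has low influences. Suppose a flattening has a singular value bounded away from $0$. Its singular vector $Q$ is a bounded multiple of a contraction of the tensor, so $Q\in\mathcal H_d$ for some $d\geq1$. By (3.2), the squared singular value is a constant times $\frac1n\sum_i\|\partial_Qu_i^{=k}\|^2$. This tends to $0$, a contradiction. ∎

## 6 Connected Symmetric Tensors Are Tree-Like

We begin with a version of the fact that a tree on $k+1$ vertices has $k$ edges. One should think of $\pi_a$ as the components that remain after deleting the vertex $a$.

**Lemma 6.1.** *Let $\Lambda=\{0,\dots,k\}$, and let $\pi_a$ be a partition of $\Lambda\setminus a$ for each $a\in\Lambda$. Suppose that for all $a\ne b$,*

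$(*)$ *every block of $\pi_a$ missing $b$ is disjoint from every block of $\pi_b$ missing $a$.*

*Then $\sum_a|\pi_a|\le2k$.*

*Proof.* Call a block a *child block* if it misses $0$. There are $\sum_a|\pi_a|-k$ pairs $(a,E)$ in which $E$ is a child block of $\pi_a$. Let $D(a)$ be the union of the child blocks of $\pi_a$.

For such a pair and $b\in E$, we claim that $D(b)\subseteq E\setminus b$. First, the block of $\pi_b$ containing $0$ also contains $a$. This is trivial if $a=0$. Otherwise it follows from $(*)$, applied to the two blocks containing $0$. So the child blocks of $\pi_b$ miss $a$. By $(*)$, they avoid all blocks of $\pi_a$ other than $E$, which proves the claim.

Assign to each pair $(a,E)$ an element $e\in E$ that maximizes $|D(e)|$. Suppose distinct pairs $(a,E)$ and $(b,E')$ receive the same $e$. Then $a\neq b$, and by $(*)$ we may assume $b\in E$. But $D(e)\subseteq E'\setminus e\subsetneq D(b)$, which contradicts the choice of $e$ in $E$. The assignment is thus injective and avoids $0$, so there are at most $k$ pairs. ∎

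The next lemma decomposes a tensor into orthogonal pieces, each carrying such a system of partitions.

**Lemma 6.2.** *At every good bias, $\mathcal E(U)\le2\operatorname{Var}U$.*

*Proof.* Fix $k\ge1$. Let $\mathcal C$ be the Hilbert space of sequences of tensors with legs $\Lambda$ that are connected, are invariant under the symmetry group of the code, and have vanishing norm on the diagonals.

The *slice* $T_i$ at leg $a$ is obtained by fixing that index to $i$ and multiplying by $\sqrt n$. All slices have norm $\|T\|$. For $a\notin D$, we have $\rho_D(T)=\frac1n\sum_i\rho_D(T_i)$.

For $E\subseteq\Lambda\setminus a$, consider those $T\in\mathcal C$ whose slices at $a$ have $E$-flattenings of bounded rank. Let $\mathsf P_{a,E}$ be the orthogonal projection onto the closure of this subspace. It is unchanged if we replace $E$ by its complement in $\Lambda\setminus a$.

*Step 1: a formula for the projection.* Let $\|T\|\le1$, with zero diagonals. Let $\Pi_i$ be the spectral projection of $\rho_E(T_i)$ onto eigenvalues at least $\delta$. Let $T^\delta$ have slices $\Pi_iT_i$. We check that $T^\delta\in\mathcal C$.

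Invariance is clear. Each slice is a combination of at most $1/\delta$ products $P\otimes P'$ of singular vectors. They satisfy $\rho_D(P)\preceq\rho_D(T_i)/\delta$ for $D\subseteq E$, and likewise for $P'$. Let $D\not\ni a$ be nonempty, and let $D'$ be a nonempty one of $D\cap E$ and $D\setminus E$. Then
$$\rho_D(T^\delta)\preceq O_\delta(1)\,\rho_{D'}(T)\otimes I,$$
so $T^\delta$ is connected. The vectors $P$ and $P'$ vanish on their own diagonals and wherever an index equals $i$. By double transitivity, they have squared norm $O_\delta(1/n)$ on any one value of an index. So $T^\delta$ has vanishing norm on the diagonals.

The tensors $T^\delta$ have orthogonal increments, so they converge as $\delta\to0$. The flattened slices of $T-T^\delta$ have operator norm at most $\sqrt\delta$. The limiting remainder is therefore orthogonal to all tensors with slices of bounded rank. Hence $\mathsf P_{a,E}T=\lim_{\delta\to0}T^\delta$.

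*Step 2: projections at the same leg.* The same truncation defines orthogonal projections $\mathsf Q_E$ on all bounded sequences of tensors. Taking the first slice is an isometry that turns $\mathsf P_{a,E}$ into $\mathsf Q_E$.

Let $P\otimes P'$ be a product across $E$. Singular values multiply under tensor products, so
$$\mathsf Q_{E'}(P\otimes P')=\mathsf Q_{E'\cap E}P\otimes\mathsf Q_{E'\setminus E}P'.$$
This lies in the ranges of both $\mathsf Q_E$ and $\mathsf Q_{E\cap E'}$. An orthogonal projection that preserves the range of another commutes with it. Thus the $\mathsf Q_E$ commute, and $\mathsf Q_E\mathsf Q_{E'}\preceq\mathsf Q_{E\cap E'}$.

On each joint eigenspace, the sets $E$ with eigenvalue $1$ are closed under complements and intersections. Their atoms form a partition $\pi_a$. Let $\mathsf N_a$ act on this eigenspace as multiplication by $|\pi_a|$.

*Step 3: projections at different legs.* Consider $\mathsf P_{a,E}$ and $\mathsf P_{b,E'}$ with $a\neq b$. Taking complements, we may assume $b\notin E$ and $a\notin E'$.

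If $E\cap E'=\emptyset$, truncation at $(b,E')$ acts only on the legs $E'\cup\{b\}$. It preserves bounded rank at $(a,E)$, so the projections commute.

If $D=E\cap E'\ne\emptyset$, we show that the ranges are orthogonal. Take $T,T'\in\mathcal C$ with zero diagonals. Let $\Pi_i$ and $\Pi_j'$ be their truncations at $(a,E)$ and $(b,E')$, viewed as operators on the legs $E\cup E'$. For $i\ne j$,
$$\|\Pi_i\Pi_j'\|_{\rm op}^2\le\operatorname{Tr}(\Pi_i\Pi_j')\le\delta^{-2}\operatorname{Tr}\big(\rho_D(T_i)\rho_D(T_j')\big).$$
By double transitivity, the last trace is the same for all $i\ne j$. It is therefore at most $\frac n{n-1}\operatorname{Tr}(\rho_D(T)\rho_D(T'))$, which tends to $0$ by connectedness. The terms $i=j$ do not contribute to $\langle T^\delta,T'^\delta\rangle$, so this inner product vanishes in the limit.

*Step 4: counting.* All the projections commute, and on every nonzero joint eigenspace the partitions satisfy $(*)$. Lemma 6.1 gives $\sum_a\mathsf N_a\preceq2k$. For symmetric $T\in\mathcal C$, all legs contribute equally, so $\langle T,\mathsf N_0T\rangle\le2\|T\|^2$.

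By Lemma 5.3, this applies to $L^{=k+1}/\sqrt n$. By (3.2), its slice is a fixed nonzero multiple of $u^{=k}$. The tensor of $h_\alpha(\xi)$ is a symmetrized product of $|\alpha|$ connected tensors. The partition of each such product consists of the leg sets of its factors, so $h_\alpha(\xi)$ is an eigenvector with eigenvalue $|\alpha|$. Thus $\sum|\alpha|U_\alpha^2\le2\sum U_\alpha^2$, where the sums run over $\alpha$ with $\sum_l\alpha_ld_l=k$. Now sum over $k\ge1$. ∎

## 7 Optimal Estimators Have Degree Above Two

The lower bound on the average degree uses only the identities (5.3).

**Lemma 7.1.** *There is an absolute constant $c>0$ such that every bounded function $F$ of independent Gaussians that has $\mathcal E(F)<\infty$ and satisfies (5.3) obeys $\mathcal E(F)\ge(2+c)\operatorname{Var}F$.*

*Proof.* Suppose $\mathcal E(F)<(2+c)\operatorname{Var}F$ with $c<1/2$. Let $s^2=\operatorname{Var}F>0$, and write
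$$y=s(\lambda+p_1+p_2+\cdots),\qquad p_1=\langle b,\zeta\rangle,\qquad p_2=\tfrac12\langle A,\zeta\zeta^\top-I\rangle,$$
where $p_N$ has Hermite degree $N$ and $A$ is symmetric. Since $\mathbb Ey=\mathbb Ey^2$, we have $s=\lambda/(1+\lambda^2)$. Put
$$w_N=\|p_N\|^2,\qquad w=w_1,\qquad r=\|p_2\|,\qquad\tau=\sum_{N\ge4}(N-2)w_N.$$
Then $\sum w_N=1$ and $\|A\|_F=\sqrt2\,r$. The matrix $M=s^{-2}\mathbb E[\nabla y\nabla y^\top]$ satisfies $M\succeq bb^\top+A^2$ and $\operatorname{Tr}M=\sum Nw_N\le2+c$.

*A companion function.* Let $\varphi=3y-2y^2$. Then $\mathbb E\varphi=\mathbb Ey$ and $\varphi^2=y(1+3F-4F^3)$, so $\operatorname{Var}\varphi=s^2$. By (5.2) and (5.3), $y^2$ has no linear part, and its quadratic part has matrix $2s^2M$. Bessel's inequality for $\varphi/s$ gives
$$9w+\tfrac12\|3A-4sM\|_F^2\le1.$$
Together with the bound on $\operatorname{Tr}M$, this yields
$$w\le\tfrac19,\qquad w_3+\tau\le w+c,\qquad r^2\ge1-w-w_3-\tfrac\tau2.\tag{7.1}$$
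In particular $r^2\ge7/9-c$.

Let $\hat A=A/\|A\|_F$, and let $e$ be a unit vector with $b=\sqrt w\,e$. Put
$$\alpha_j=e^\top\hat A^je,\qquad\beta=\alpha_2-\alpha_3\ge0,\qquad\delta=w(1-\alpha_1)+2r^2\beta\ge0.$$
Since $I-\hat A\succeq0$, we have $\langle I-\hat A,M\rangle\ge\delta$. Pairing $3A-4sM$ with $\hat A$ now gives
$$3r-\sqrt{1-9w}\le\frac{2\sqrt2\,\lambda}{1+\lambda^2}\,(2+c-\delta).\tag{7.2}$$

*The identities in the Hermite basis.* Let $p_k\diamond p_N$ be the top-degree part of $p_kp_N$. Multiplication $p_1\diamond{}$ is the adjoint of $\langle b,\nabla\rangle$, and $p_2\diamond{}$ is the adjoint of $\frac12\langle A,\nabla^2\rangle$. We use the standard formulas
$$\|p_k\diamond p_N\|^2\le\tbinom{N+k}kw_kw_N,\qquad\|p_1\diamond p_2\|^2=wr^2+|Ab|^2=wr^2(1+2\alpha_2).$$

The second-order identity in (5.3) says that $\lambda r^2+\sum_{N\ge1}\langle p_2\diamond p_N,p_{N+2}\rangle=0$. Apply Cauchy–Schwarz to the terms $N\ge2$, using $\sum_{N\ge2}Nw_{N+2}=\tau$. The weight $\binom{N+2}2/N$ equals $3$ for $N=2$, equals $\frac{10}3$ for $N=3$, and is at most $\frac{15}8(N-2)$ for $N\ge4$. Hence
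$$\lambda r\le\sqrt{ww_3(1+2\alpha_2)}+\sqrt{\tau\big(3r^2+\tfrac{10}3w_3+\tfrac{15}8\tau\big)}.\tag{7.3}$$

The first-order identity says that $\lambda w+b^\top Ab+\sum_{N\ge2}\langle p_1\diamond p_N,p_{N+1}\rangle=0$. By Cauchy–Schwarz,
$$\sum_{N\ge3}\sqrt{(N+1)w_Nw_{N+1}}\le\sqrt{\tau(2w_3+\tau)}\le w_3+\tau.$$
Hence
$$w(\lambda+\sqrt2\,r\alpha_1)\le r\sqrt{ww_3(1+2\alpha_2)}+\sqrt w\,(w_3+\tau).\tag{7.4}$$

Finally, $t^2-t-7t^2(1-t)=(1-t)(-t)(1+7t)\le\frac87\cdot\frac1{28}$ for $t\in[-1,1]$. Applying this to the spectrum of $\hat A$ gives
$$\alpha_2\le\alpha_1+7\beta+0.041.\tag{7.5}$$

All variables in (7.1)–(7.5) lie in a fixed compact set, with $\lambda$ bounded by (7.3). If the lemma failed for every $c>0$, the system would have a solution with $c=0$. Lemma B.1 rules this out. ∎

## 8 Wrapping Up

Choose $\theta_0>0$ with $2(1-\theta_0^2)^{-2}<2+c$. Let $\kappa(\theta)$ be the capacity, in bits, of the BSC of bias $\theta$. Set $R_0=\kappa(\theta_0)$.

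**Lemma 8.1.** *For every good $\theta<\theta_0$, we have $q(\theta)\in\{0,1\}$.*

*Proof.* The derivative of $t\mapsto\operatorname{atanh}(\theta t)$ on $[-1,1]$ lies between $\theta$ and $\theta/(1-\theta^2)$. By Lemmas 7.1 and 6.2,
$$(2+c)\operatorname{Var}F\le\mathcal E(F)\le\frac{\mathcal E(U)}{\theta^2}\le\frac{2\operatorname{Var}U}{\theta^2}\le\frac{2\operatorname{Var}F}{(1-\theta^2)^2}.$$
Thus $q(1-q)=\operatorname{Var}F=0$. ∎

*Proof of Theorem 1.2.* Every subsequence has a further subsequence as in Lemma 5.1, and it suffices to argue along it. Since $H(Y_i\mid Y_{\sim i})\ge1-q_n$, we have
$$\kappa(\theta)-q_n\le\frac{I(X;Y)}n\le\min\{R+o(1),\kappa(\theta)\}.$$
If $q=0$, this gives $I(X;Y)/n\to\kappa(\theta)$. If $q=1$, then $H(X\mid Y)\le\sum_iH(X_i\mid Y_{\sim i})=o(n)$, so $I(X;Y)/n\to R$. In both cases the limit equals $\min\{R,\kappa(\theta)\}$. Mutual information is monotone in $\theta$, so the conclusion extends from good biases to all $\theta<\theta_0$. ∎

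For other channels, we use the known fact that the BSC is the least capable BMS channel of a given capacity [Şaş11], and recall its proof. The final step from entropy to bit errors is also known; see, for example, [Kas26].

*Proof of Theorem 1.1 and Corollary 1.3.* A BMS channel $W$ is equivalent to a BSC with a random bias $D\in[0,1]$ known to the receiver. For an input of mean $t$, its mutual information is
$$I_W(t)=\sum_{k\ge1}\frac{(1-t^{2k})\,\mathbb ED^{2k}}{2k(2k-1)\ln2}\ \ge\ (1-t^2)\operatorname{cap}(W).$$
Choose $\theta<\theta_0$ with $R<\kappa(\theta)<\operatorname{cap}(W)$. Since $\|D\|_{2k}$ is nondecreasing, $\mathbb ED^{2k}-\theta^{2k}$ changes sign at most once, from negative to nonnegative. The weights $1-t^{2k}$ are nondecreasing in $k$. So the inequality $I_W(t)\ge I_{\rm BSC}(t)$ extends from $t=0$ to all $t$.

Replacing the BSC by $W$ one coordinate at a time therefore cannot decrease $I(X;Y)$. By Theorem 1.2, $H(X\mid Y)=o(n)$ on every BMS channel of capacity greater than $R$. Deleting the parity coordinate of an extended BCH code changes this entropy by at most one bit.

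Now erase a random set $E$ of outputs, each with probability $\varepsilon>0$, where $(1-\varepsilon)\operatorname{cap}(W)>R$. With $t_i=\mathbb E[X_i\mid Y_{\sim i}]$,
$$o(n)=H(X\mid Y_{E^c},E)\ge\varepsilon\sum_iI(X_i;Y_i\mid Y_{\sim i})\ge\varepsilon\operatorname{cap}(W)\sum_i\mathbb E(1-t_i^2).$$
Guessing the sign of $t_i$ fails with probability at most $\frac12\mathbb E(1-t_i^2)$. So the bit error probability tends to $0$. ∎

## Conclusions

At low rates, double transitivity alone suffices for capacity on all BMS channels. Sections 5–7 hold at every bias, so the remaining obstacle at higher rates is the comparison between $F$ and $\operatorname{atanh}(\theta F)$. A natural next step is to show that $F$ is an even function of its Gaussian coordinates. It would also be valuable to make the argument quantitative enough to bound the block error probability of BCH codes.

## A Omitted proof from Section 3

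*Proof of Lemma 3.1.* The product rule on the biased cube is
$$\partial_J(PQ)=\sum_{J_1\cup J_2=J}\ \prod_{j\in J_1\cap J_2}\Big(-\frac{2Z_j}\sigma\Big)\,\partial_{J_1}P\,\partial_{J_2}Q.\tag{A.1}$$
By this rule and hypercontractivity, the algebraic direct sum of the $\mathcal H_d$ is an algebra, and multiplication is continuous in bounded degree.

For $d\geq1$, call $\xi\in\mathcal H_d$ *primitive* if it is orthogonal to $PQ$ for all $P\in\mathcal H_a$ and $Q\in\mathcal H_{d-a}$ with $0<a<d$. Primitive elements are connected. Otherwise, the top singular vectors $P,Q$ of some flattening would be bounded multiples of contractions of $\xi$. They would then lie in $\mathcal H_a$ and $\mathcal H_{d-a}$, with $\langle\xi,PQ\rangle\ne0$. Let $(\xi_l)$ be the union of orthonormal bases of the primitive elements of each degree.

For primitive $\xi$, the operator $\partial_\xi$ is a derivation of this algebra. To see this, multiply (A.1) by $\hat\xi(J)$ and sum over $J$. Two kinds of extra terms appear.

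- Terms with $J_1,J_2$ disjoint and of given sizes $a,b\ge1$ sum to at most a constant times $|\nabla^aP||\nabla^bQ|$ times the operator norm of a flattening of $\xi$. This tends to $0$ in $L^2$.
- Terms with $J_1\cap J_2\ne\emptyset$ have total squared norm $O(\sum_j\|\partial_jP\|^2\|\partial_jQ\|^2)$, by Cauchy–Schwarz and hypercontractivity. This tends to $0$ because the influences are low.

Connectedness and orthonormality give $\partial_{\xi_l}\xi_m=\delta_{lm}$. This proves item 3.

Since $\mathbb E[\xi P]=\mathbb E[\partial_\xi P]$, we obtain $\lim\mathbb E[\xi_lp(\xi)]=\lim\mathbb E[(\partial_lp)(\xi)]$. This recursion determines the Gaussian moments, which proves item 1.

For item 2, let $\mathcal V_d$ be the closed span of the monomials $\xi^\alpha$ with $\sum\alpha_ld_l\le d$. We show by induction that $\mathcal V_d=\bigoplus_{k\le d}\mathcal H_k$. The space $\mathcal V_d$ contains all lower degrees and, by continuity, all products $PQ$ as above. It therefore contains their degree-$d$ parts. It also contains the orthogonal complement of these parts in $\mathcal H_d$, namely the primitive elements. This completes the induction. The $h_\alpha(\xi)$ are orthonormal by item 1, so item 2 follows. ∎

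## B A Numerical Fact

**Lemma B.1.** *For $c=0$, the system (7.1)–(7.5) has no solution with $w,w_3,\tau,\lambda,\alpha_2,\beta\ge0$, $\alpha_1\le1$ and $0\le r\le1$.*

*Proof.* We use three tangent-line bounds, valid for $\lambda\ge0$ and $0\le x\le\frac13$:
$$\frac{4\sqrt2\,\lambda}{1+\lambda^2}\le1.016+2.5\lambda,\tag{B.1}$$
$$\sqrt{1-9x^2}+2.5x+3.19x^2\le1.495,\tag{B.2}$$
$$\sqrt{1-9x^2}+4.55x+1.972x^2\le1.981.\tag{B.3}$$
Inequality (B.1) is trivial for $\lambda\ge1$. On $[0,1]$ it follows from concavity and the tangent at $0.5274$. The left sides of (B.2) and (B.3) are concave. At $x=0.272$, the first has value below $1.4941$ and slope in $(0,0.001)$. At $x=0.295$, the second has value below $1.9795$ and slope in $(0,0.012)$.

Suppose there is a solution. If $w=0$, then $r=1$ and $\lambda=0$, which contradicts (7.2). So we may define
$$x=\sqrt w,\qquad v=w_3/w\in[0,1],\qquad D=\sqrt{v(1+2\alpha_2)}.$$
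By (7.1), $\tau\le w(1-v)$ and $r^2\ge1-\frac12w(3+v)\ge\frac79$. Hence $1/r\le1.134$, and
$$3r\ge3-1.595(1-r^2)\ge3-2.3925w-0.7975wv\ge3-3.19w.\tag{B.4}$$
The left side of (7.2) is thus at least $2$, so $2\sqrt2\lambda/(1+\lambda^2)\ge1$. Now (7.2) and (B.1) give
$$3r+\delta\le\sqrt{1-9w}+1.016+2.5\lambda.\tag{B.5}$$

By (B.2), (B.4) and (B.5), we have $\lambda\ge x+0.195$. Then (7.4) yields $\sqrt2\,\alpha_1\le D-0.195$. Since $2r^2\ge14w$,
$$\delta\ge w(1.137-0.708D+14\beta).\tag{B.6}$$
By (7.5), $D^2\le v(G+\sqrt2D)$ with $G=0.807+14\beta$. Solving this and using $\sqrt{vt}\le v+t/4$, we get
$$D\le\frac v{\sqrt2}+\sqrt{v\Big(G+\frac v2\Big)}\le1.833v+0.202+3.5\beta.\tag{B.7}$$

Next, $w/r^2\le2/(15-v)$. By convexity in $v$,
$$\frac w{r^2}\Big(\frac{10}3v+\frac{15}8(1-v)\Big)\le\frac{45+35v}{12(15-v)}\le0.25+0.23v.$$
Also $(1-v)(3.25+0.23v)\le(1.819-0.973v)^2$, since the difference is a quadratic with negative discriminant. Using $x\ge3w$, inequality (7.3) gives
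$$\lambda\le1.134wD+1.819x-2.919wv.\tag{B.8}$$

Substituting (B.4), (B.6) and (B.8) into (B.5), we obtain
$$1.984\le\sqrt{1-9x^2}+4.55x+w\,(1.256+3.543D-6.499v-14\beta).$$
By (B.7), the last bracket is at most $1.972$. This contradicts (B.3). ∎
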